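\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\kb}{\overline{k}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}[subsubsection]{Theorem}
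\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{Mirror symmetry on the Hitchin fibration at primes dividing the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove topological mirror symmetry for twisted $\SL_n$ and $\PGL_n$-Higgs bundles on a curve over a finite field whose characteristic $p$ is allowed to divide $n$. The first moduli space can then be singular, the second need not be an orbifold, and the Betti numbers depend on the $p$-rank of the curve. The result is an isomorphism of complexes on the Hitchin base, with twisted sectors indexed by the homomorphisms from $\mu_n$ to the Jacobian. It is the tame part of an identity between $p$-adic integrals, which also matches infinitely many wildly ramified sectors with wildly ramified characters.
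\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In this paper we formulate and prove the topological mirror symmetry of Hausel and Thaddeus \cite{HT} in the characteristics which divide the rank.

\subsection{Reminders on topological mirror symmetry}
Let $C$ be a smooth projective connected curve of genus $g\geq 2$ over an algebraically closed field, with Jacobian $J$ and canonical bundle $K$. Fix $n\geq 2$ and a line bundle $L$ whose degree $d$ is prime to $n$. Let $\cM$ be the moduli space of stable Higgs bundles $(E,\theta)$ of rank $n$ and degree $d$. The space of twisted $\SL_n$-Higgs bundles is the closed subscheme $\M\subset\cM$ on which $\det E\cong L$ and $\tr\theta=0$. It comes with the Hitchin fibration
\[h:\M\longrightarrow \A=\bigoplus_{i=2}^n H^0(C,K^i).\]
The group scheme $\Gamma=J[n]$ acts on $\M$ by tensor product, and the mirror partner of $\M$ is the stack $[\M/\Gamma]$ of $\PGL_n$-Higgs bundles.

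Over the complex numbers, Hausel and Thaddeus predicted that the Hodge numbers of $\M$ are the twisted stringy Hodge numbers of the orbifold $[\M/\Gamma]$. Groechenig, Wyss and Ziegler proved this by $p$-adic integration \cite{GWZ}. Loeser and Wyss lifted it to an identity of virtual Chow motives \cite{LW}, Maulik and Shen to an isomorphism of complexes on $\A$ \cite{MS}, and Hoskins and Pepin Lehalleur to an isomorphism of motives \cite{HPL}.

In all these results $n$ is invertible in the ground field. When the characteristic $p$ divides $n$, both sides change in nature. The group scheme $\Gamma$ is not reduced, and the isogeny between dual Hitchin fibers is inseparable. If $C$ has positive $p$-rank, then $\M$ is singular and $[\M/\Gamma]$ is not a Deligne--Mumford stack (Remark \ref{singular}). Over a local field of characteristic $p$ there are infinitely many $\Gamma$-torsors, so the $p$-adic volume of $[\M/\Gamma]$ has infinitely many twisted sectors.

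\subsection{Cyclotomic sectors}\label{sectors}
From now on the ground field is the algebraic closure $\kb$ of a finite field of characteristic $p$. We fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\mathbb{C}$, and we set $\e(x)=\exp(2\pi i x)$.

We index the twisted sectors by the homomorphisms $\gamma:\mu_n\to\Gamma$ instead of the points of $\Gamma$. This is the point of view of the cyclotomic inertia stack of \cite{AGV}, used for $p$-adic integration in \cite{GWZ2}. The Weil pairing identifies $\Gamma$ with its Cartier dual. Hence $\gamma$ has a dual $\gamma^\vee:\Gamma\to\ZZ/n$ and defines a character
\[\varrho_\gamma=\e(\gamma^\vee/n):\Gamma(\kb)\longrightarrow\Ql^\times .\]
The map $\gamma\mapsto\varrho_\gamma$ is an isomorphism from $\Hom(\mu_n,\Gamma)$ onto the character group of $\Gamma(\kb)$.

We write $\M^\gamma$ for the fixed scheme of $\mu_n$ acting through $\gamma$. If $\gamma$ has order $m$, we put
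\[c_\gamma=n^2(g-1)\Bigl(1-\frac1m\Bigr).\]
A character in superscript denotes an isotypical component for the action of $\Gamma(\kb)$.

\subsection{The main results}
The following theorem places no condition on $p$ and $n$.

\begin{theorem}\label{intro1}
For every $\gamma:\mu_n\to\Gamma$ and every integer $s$ prime to $n$, there is an isomorphism in $D^b_c(\A,\Ql)$
\[(Rh_*\overline{\QQ}_{\ell,\M})^{\varrho_\gamma^s}\cong (Rh_*\overline{\QQ}_{\ell,\M^\gamma})^{\varrho_\gamma^s}[-2c_\gamma](-c_\gamma).\]
In particular
\[H^i(\M,\Ql)\cong\bigoplus_{\gamma:\,\mu_n\to\Gamma}H^{i-2c_\gamma}(\M^\gamma,\Ql)^{\varrho^s_\gamma}(-c_\gamma),\]
and the same holds with compact supports.
\end{theorem}

The right hand side is the twisted stringy cohomology of $[\M/\Gamma]$. For $p\nmid n$, a primitive $n$-th root of unity identifies $\Hom(\mu_n,\Gamma)$ with $\Gamma$ and one finds the usual statement. For $p\mid n$ there are fewer sectors, and the cohomology differs from the one in characteristic zero. Here is the simplest instance.

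\begin{corollary}\label{intro2}
Assume that $n=p$, and let $f$ be the $p$-rank of $C$. The sum of the non-trivial isotypical components of $H^*(\M,\Ql)$ has Poincar\'e polynomial
\[\frac{p^f-1}{p}\;z^{2p(p-1)(g-1)}\left((1+z)^{(p-1)(2g-2)}-\Bigl(\frac{1-(-z)^p}{1+z}\Bigr)^{2g-2}\right).\]
\end{corollary}

The wildly ramified sectors do not appear in Theorem \ref{intro1}, but they have mirror partners too. Choose a large enough finite field of definition $k$, and put $\cO=k[\![t]\!]$ and $F=k(\!(t)\!)$. The flat cohomology group $H^1(F,\Gamma)$ carries a natural quadratic form $Q$ with values in $\QQ/\ZZ$. A class $\tau\in H^1(F,\Gamma)$ determines two objects:
\begin{itemize}
\item a twisted form $\cM^\tau$ of $\cM$ over $F$, with its compact set of integral points $\cM^\tau(\cO)$;
\item a character $\chi_\tau$ of $J(F)/nJ(F)$.
\end{itemize}
Every continuous character of $J(F)/nJ(F)$ arises in this way, and there are infinitely many when $p\mid n$. Let $\omega$ be a volume form on $\cM$, and let $\det:\cM\to J$ send $(E,\theta)$ to $\det E\otimes L^{-1}$. Both descend to $\cM^\tau$.

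\begin{theorem}\label{intro3}
For every $\tau\in H^1(F,\Gamma)$,
\[\int_{\cM(\cO)}\chi_\tau(\det x)\,|\omega|=\e(Q(\tau))\int_{\cM^\tau(\cO)}\chi_\tau(\det x)\,|\omega| .\]
\end{theorem}

The left hand side is a Fourier coefficient of the volume of the space of Higgs bundles with fixed determinant, seen as a function of the determinant. The right hand side is the contribution of the sector $\tau$.

Let us say what is not proved here. Theorem \ref{intro1} concerns $\ell$-adic sheaves, and we do not lift it to Chow motives. We do not evaluate the wild sectors in closed form, and we do not claim that their sum converges.

\subsection{Strategy of proof}
We follow \cite{GWZ} in integrating along the smooth Hitchin fibers, and in isolating isotypical components by a Fourier transform. From \cite{LW} we take the idea of working with twists by $\Gamma$-torsors and with the pairing attached to a self-dual isogeny.

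The argument on a single fiber is different from theirs. A smooth Hitchin fiber with fixed determinant is a torsor $Y$ under a Prym variety $\Pi$. The set of $\tau$ for which $Y^\tau$ has a rational point is empty or a coset of
\[S=\ker\bigl(H^1(F,\Gamma)\to H^1(F,\Pi)\bigr).\]
By a theorem of Poonen and Rains \cite{PR}, valid for inseparable polarizations, $S$ is maximal isotropic for the quadratic form attached to the theta group of $\Pi$. We show that this form is $-Q$ for every fiber. The characteristic function of a coset of a maximal isotropic subgroup is fixed by convolution with the Gaussian $\e(Q)$. This linear relation is the same on all fibers, so it can be integrated over the base, and Theorem \ref{intro3} follows. No N\'eron model or gerbe is needed, and neither is any information on the class of $Y$.

We then take for $\tau$ the image under $\gamma$ of the torsor of $n$-th roots of $t$. Since $\mu_n$ is linearly reductive and $\cM$ is smooth, both integrals become character sums over $k$. The singular space $\M$ enters only at the last step, where purity turns equalities of character sums into isomorphisms.

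\subsection{Organization of the paper}
Section \ref{sec2} collects facts on measures, twists and pure complexes. In Section \ref{sec3} we compute the volume of a cyclotomic sector. Section \ref{sec4} studies the quadratic form $Q$. In Section \ref{sec5} we state precise versions of the two theorems and deduce the first from the second, which is proved in Section \ref{sec6}. The Appendix contains the proof of Corollary \ref{intro2}.

\section{Reminders and complements on $p$-adic integration}\label{sec2}

\subsection{Measures}\label{measures}
Let $k$ be a finite field with $q$ elements, $\cO=k[\![t]\!]$ and $F=k(\!(t)\!)$. A top degree form $\omega$ on a smooth $F$-variety $Y$ defines a measure $|\omega|$ on $Y(F)$, normalized by $\vol(\cO)=1$. These measures satisfy the change of variables formula, and Fubini's theorem along smooth morphisms. Nowhere dense closed subvarieties have measure zero.

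Suppose that $Y$ is a torsor under an abelian variety $A$. Top degree forms on $Y$ then correspond canonically to invariant top degree forms on $A$. For corresponding forms, the volume of $Y(F)$ is that of $A(F)$ if $Y(F)\neq\emptyset$, and is zero otherwise.

\subsection{Twisting}\label{twisting}
Cohomology of group schemes is always flat cohomology. Let $\Gamma$ be a finite commutative group scheme acting on a quasi-projective $F$-scheme $Y$, and let $\tau$ be a $\Gamma$-torsor over $F$. We set
\[Y^\tau=(Y\times\tau)/\Gamma,\]
for the anti-diagonal action. It becomes isomorphic to $Y$ over any field extension splitting $\tau$, so it is smooth if $Y$ is. By flat descent, $\Gamma$-invariant morphisms and differential forms on $Y$ induce morphisms and forms on $Y^\tau$, which we denote by the same letters.

If $Y$ is a torsor under an abelian variety $A$ and $\Gamma$ acts through $i:\Gamma\to A$, then
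\begin{equation}\label{twistclass}
[Y^\tau]=[Y]+i_*\tau\quad\text{in }H^1(F,A).
\end{equation}

\subsection{Three lemmas}
For a complex $\cF$ on a $k$-variety, $t_\cF(x)$ denotes the trace of Frobenius on its stalk at a point $x$ with values in a finite field.

\begin{lemma}\label{split}
Over $\kb$, every central extension of $\mu_n$ by $\Gm$ splits.
\end{lemma}

\begin{proof}
The commutator pairing corresponds to a homomorphism $\mu_n\to\ZZ/n$. It therefore factors through the \'etale quotient of $\mu_n$. This quotient is cyclic and the pairing is alternating, so the extension is commutative. It is then diagonalizable, and its character group is an extension of $\ZZ$ by $\ZZ/n$, which splits.
\end{proof}

\begin{lemma}\label{pure}
Let $\cF$ and $\cF'$ be pure complexes of weight $0$ on a $k$-variety $B$. If $t_\cF=t_{\cF'}$ on $B(k')$ for all finite extensions $k'/k$, then $\cF\cong\cF'$ on $B_{\kb}$.
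\end{lemma}

\begin{proof}
The two complexes have the same class in the Grothendieck group \cite[Th\'eor\`eme 1.1.2]{Lau}. Their $i$-th perverse cohomology sheaves are pure of weight $i$, so they have the same semisimplification. We conclude by \cite[5.3.8, 5.4.5]{BBD}.
\end{proof}

Let $J$ be an abelian variety over $k$ and $\Gamma=J[n]$, and assume that $\Gamma(k)=\Gamma(\kb)$. Up to a universal homeomorphism, $[n]:J\to J$ is an \'etale cover with group $\Gamma(k)$. For a character $\varrho$ of $\Gamma(k)$, the $\varrho^{-1}$-isotypical part $\cF_\varrho$ of $[n]_*\Ql$ is thus a local system of rank one. We write $\kappa_\varrho=t_{\cF_\varrho}$.

\begin{lemma}\label{isotypic}
Let $Z$ be a smooth $k$-variety with an action of $J$, and let $h:Z\to B$ be proper and $J$-invariant. Let $\det:Z\to J$ be a morphism such that $\det(w\cdot x)=nw+\det x$, and put $Z_0=\det^{-1}(0)$ and $\cF=(Rh_*\overline{\QQ}_{\ell,Z_0})^\varrho$. Then
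\begin{equation}\label{kunneth}
Rh_*{\det}^*\cF_\varrho\cong\cF\otimes R\Gamma(J_{\kb},\Ql).
\end{equation}
The complex $\cF$ is pure of weight $0$, and for $b\in B(k)$
\[\#J(k)\cdot t_\cF(b)=\sum_{x\in Z(k),\ h(x)=b}\kappa_\varrho(\det x).\]
\end{lemma}

\begin{proof}
The action map $Z_0\times J\to Z$ is the base change of $[n]$ along $\det$. An element $g\in\Gamma(k)$ acts on its source by $(y,w)\mapsto((-g)\cdot y,w+g)$. Translations act trivially on the cohomology of $J$, so \eqref{kunneth} follows from the K\"unneth formula. The left hand side of \eqref{kunneth} is pure of weight $0$ by Deligne's theorem, and $\cF$ is a direct summand of it. The last assertion is the trace formula.
\end{proof}

Note that $Z_0$ is not assumed to be smooth.

\section{Orbifold volumes}\label{sec3}

\subsection{Twisted arcs and weights}\label{arcs}
Let $X$ be a smooth quasi-projective $k$-variety of pure dimension $D$. Suppose that $\mu_n$ acts on $X$ and preserves a nowhere vanishing $D$-form $\omega$. We allow $p\mid n$. As $\mu_n$ is linearly reductive, the fixed scheme $X^{\mu_n}$ is smooth, and its tangent spaces are the invariants in those of $X$.

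Put $R=k[\![t^{1/n}]\!]$, and let $T=\Spec R[1/t]$, a $\mu_n$-torsor over $F$. The $F$-points of $X^T$ are the morphisms $x:T\to X$ such that $x(\zeta^{-1}y)=\zeta x(y)$. We denote by $X^T(\cO)$ the set of those which extend to $\Spec R$. Evaluation at the closed point gives a map
\[\mathrm{sp}:X^T(\cO)\longrightarrow X^{\mu_n}(k).\]

Let $x_0\in X^{\mu_n}(k)$. By linear reductivity there are eigenfunctions $z_1,\dots,z_D$ on an invariant neighbourhood $V$ of $x_0$, which vanish at $x_0$ and define an \'etale map $V\to\mathbb{A}^D$. Let $c_i\in\{1,\dots,n\}$ be the integer such that $z_i\circ x\in t^{c_i/n}F$ for all $x\in V^T(F)$. It depends only on the character by which $\mu_n$ acts on $z_i$. We set
\[w(x_0)=\frac1n\sum_{i=1}^Dc_i .\]

\subsection{The volume formula}
For $p\nmid n$ the next statement goes back to \cite{DL} and \cite{Ya}. The argument is unchanged for general $n$.

\begin{proposition}\label{orbvol}
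The fiber $\mathrm{sp}^{-1}(x_0)$ has volume $q^{-w(x_0)}$. If $T_{x_0}X$ carries an invariant non-degenerate bilinear form, then $w(x_0)=D-c$, where $2c$ is the codimension of $X^{\mu_n}$ at $x_0$.
\end{proposition}

\begin{proof}
The functions $z_i$ identify the points of $X(R)$ reducing to $x_0$ with $(t^{1/n}R)^D$. By uniqueness of liftings along an \'etale map, such a point is equivariant if and only if its image in $\mathbb{A}^D$ is. This means that $z_i\in t^{c_i/n}\cO$ for all $i$. Hence the functions $y_i=t^{-c_i/n}z_i$ define an \'etale map $V^T\to\mathbb{A}^D_F$ which sends $\mathrm{sp}^{-1}(x_0)$ bijectively onto $\cO^D$.

Write $\omega=u\,dz_1\wedge\dots\wedge dz_D$. The unit $u$ is an eigenfunction which does not vanish at a fixed point, so it is invariant. Thus $w(x_0)$ is an integer, and on $V^T$
\[\omega=u\,t^{w(x_0)}\,dy_1\wedge\dots\wedge dy_D .\]
Since $|u|=1$ on $\mathrm{sp}^{-1}(x_0)$, the first assertion follows.

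The value $n$ occurs $D-2c$ times among the $c_i$. In the presence of an invariant form, the values $j$ and $n-j$ occur equally often for $0<j<n$. So $w(x_0)=(D-2c)+c$.
\end{proof}

\section{Theta groups, isogenies and pairings}\label{sec4}

\subsection{The quadratic form of a polarization}\label{form}
Let $A$ be an abelian variety over $F$ and $\cL$ a symmetric ample line bundle on $A$. Let $\Gamma$ be the kernel of the polarization $\phi_\cL:A\to\widehat A$, which may be inseparable. Mumford's theta group is a central extension
\[1\longrightarrow\Gm\longrightarrow\cG(\cL)\longrightarrow\Gamma\longrightarrow1 .\]
Its connecting map, introduced by Zarhin \cite{Za}, is a function
\[Q_\cL:H^1(F,\Gamma)\longrightarrow H^2(F,\Gm)=\QQ/\ZZ .\]

The group $H^1(F,\Gamma)$ is locally compact, and the connecting homomorphism $\delta:\widehat A(F)\to H^1(F,\Gamma)$ is continuous \cite{Ces}. We use the following consequence of local flat duality \cite[III.6.10, III.7.8]{Mi}.

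\begin{theorem}[{Poonen--Rains \cite[\S4]{PR}}]\label{PRthm}
\leavevmode
\begin{enumerate}
\item The function $Q_\cL$ is a quadratic form. Up to sign, the pairing
\[\langle x,y\rangle=Q_\cL(x+y)-Q_\cL(x)-Q_\cL(y)\]
is the cup product for the Weil pairing of $\phi_\cL$. It identifies $H^1(F,\Gamma)$ with its Pontryagin dual.
\item The subgroup $W=\delta(\widehat A(F))=\ker(H^1(F,\Gamma)\to H^1(F,A))$ is compact and open. It satisfies $Q_\cL|_W=0$ and $W=W^\perp$.
\end{enumerate}
\end{theorem}

A subgroup with the properties listed in (2) will be called \emph{Lagrangian}.

For the rest of this section, $J$ is an abelian variety over $k$ with a symmetric line bundle $\Theta_J$ defining a principal polarization. We identify $J$ with its dual and take $\cL=\Theta_J^{\otimes n}$, so that $\Gamma=J[n]$. We write
\[H=H^1(F,\Gamma),\qquad Q=Q_\cL,\qquad U=\delta(J(F)).\]
For $\tau\in H$ and $u\in J(F)$ we put
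\[\chi_\tau(u)=\e(\langle\tau,\delta u\rangle).\]
By Theorem \ref{PRthm}, $\tau\mapsto\chi_\tau$ identifies $H/U$ with the Pontryagin dual of $J(F)/nJ(F)$. If $p\mid n$, then $[n]$ has zero differential, so $nJ(F)$ has measure zero and $H/U$ is infinite.

\subsection{Complementary abelian subvarieties}
Let $P$ be an abelian variety over $F$ with a symmetric line bundle $\Theta$ defining a principal polarization. Let $j:J_F\to P$ be a closed immersion of abelian varieties such that $j^*\Theta\cong\cL$. We denote by $\Nm:P\to J_F$ the dual of $j$, so that $\Nm\circ j=n$.

\begin{proposition}\label{complement}
The morphism $\Nm$ is smooth and surjective, and its kernel $\Pi$ is an abelian variety containing $j(\Gamma)$. The subgroup
\[S=\ker\bigl(H\to H^1(F,\Pi)\bigr)\]
is Lagrangian for $Q$.
\end{proposition}

\begin{proof}
Dualizing $0\to J_F\to P\to P/J_F\to0$ gives an exact sequence of abelian varieties $0\to\Pi\to P\to J_F\to0$. This proves the first assertion.

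Let $\cN=\Theta|_\Pi$. The polarization $\phi_\cN$ is the composite $\Pi\to P\to P/J_F=\widehat\Pi$. Its kernel is the scheme-theoretic intersection $\Pi\cap j(J_F)=j(\Gamma)$. By Theorem \ref{PRthm}, $S$ is Lagrangian for $Q_\cN$. It remains to show that $Q_\cN=-Q$.

The addition map $\Pi\times J_F\to P$ is an isogeny, whose kernel is $\Gamma$ embedded by $(j,-1)$. Since $\Nm$ vanishes on $\Pi$, the seesaw principle shows that the pullback of $\Theta$ is $\cN\boxtimes\cL$. A pullback is linearized for the kernel, so the theta group of $\cN\boxtimes\cL$ splits over this copy of $\Gamma$. In other words, the Baer sum of $\cG(\cN)$ and $[-1]^*\cG(\cL)$ is trivial. Connecting maps are additive for Baer sums, so
\[Q_\cN(\tau)=-Q(-\tau)=-Q(\tau).\qedhere\]
\end{proof}

\subsection{Gaussian integrals}
We normalize the Haar measure on $H$ by $\vol(U)=1$. Every Lagrangian subgroup $S$ then has volume $1$. Indeed, the pairing between the finite groups $S/(S\cap U)$ and $U/(S\cap U)$ has trivial kernel on both sides, so they have the same order.

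\begin{lemma}\label{gauss}
Let $\Sigma\subset H$ be empty or a coset of a Lagrangian subgroup, and let $s$ be an integer prime to $n$. For all $\sigma,\tau\in H$,
\begin{equation}\label{gauss1}
\mathbf 1_\Sigma(\sigma)=\int_H\e(sQ(x-\sigma))\,\mathbf 1_\Sigma(x)\,dx
\end{equation}
and
\begin{equation}\label{gauss2}
\int_U\e(s\langle\tau,u\rangle)\,\mathbf 1_\Sigma(u)\,du=\e(sQ(\tau))\int_U\e(s\langle\tau,u\rangle)\,\mathbf 1_\Sigma(\tau+u)\,du .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\Sigma-\sigma=\rho+S$ with $S$ Lagrangian. The right hand side of \eqref{gauss1} is then
\[\e(sQ(\rho))\int_S\e(\langle s\rho,x\rangle)\,dx .\]
It vanishes unless $s\rho\in S^\perp=S$. As $H$ is killed by $n$, this condition means that $\rho\in S$, that is, $\sigma\in\Sigma$. In that case $Q(\rho)=0$ and the value is $1$. This proves \eqref{gauss1}.

Now take $\sigma\in U$. Then $Q(x-\sigma)=Q(x)-\langle x,\sigma\rangle$, and $\langle x,\sigma\rangle$ depends only on $x$ modulo $U$. So \eqref{gauss1} reads
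\[\mathbf 1_\Sigma(\sigma)=\sum_{\tau\in H/U}\e(-s\langle\tau,\sigma\rangle)\int_U\e(sQ(\tau+u))\,\mathbf 1_\Sigma(\tau+u)\,du .\]
The sum is finite because $\Sigma$ is compact. Distinct classes $\tau$ give distinct characters of $U$, so this is the Fourier expansion of $\mathbf 1_\Sigma|_U$. Comparing coefficients and using $Q(\tau+u)=Q(\tau)+\langle\tau,u\rangle$, we obtain \eqref{gauss2}.
\end{proof}

\subsection{Tame classes}\label{tame}
We say that $k$ is \emph{large enough} if $\Gamma(k)=\Gamma(\kb)$ and the pullback of $\cG(\cL)$ along every $\gamma:\mu_n\to\Gamma$ splits over $k$. The first condition implies that all the $\gamma$ are defined over $k$. By Lemma \ref{split} both conditions hold after a finite extension, and they persist under further extensions.

Let $T$ be the torsor of \ref{arcs}, and put $\tau_\gamma=\gamma_*T\in H$.

\begin{lemma}\label{tamelem}
Assume that $k$ is large enough. Then $Q(\tau_\gamma)=0$. Moreover, there is a sign $\epsilon$ such that
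\[\chi_{\tau_\gamma}(u)=\kappa_{\varrho_\gamma}(\bar u)^{\epsilon}\]
for every $u\in J(F)=J(\cO)$ with reduction $\bar u\in J(k)$.
\end{lemma}

\begin{proof}
The homomorphism $\gamma$ lifts to $\cG(\cL)$, hence so does the torsor $\tau_\gamma$. Thus $Q(\tau_\gamma)=0$.

By functoriality of the cup product, $\langle\tau_\gamma,\delta u\rangle$ is, up to a sign fixed by conventions, the invariant of $T\cup\xi$ with $\xi=\gamma^\vee_*\delta u\in H^1(F,\ZZ/n)$. This is the class of the cyclic algebra attached to $\xi$ and $t$. The torsor $\delta u=[n]^{-1}(u)$ extends over $\cO$, so $\xi$ is unramified, with special fiber $\gamma^\vee_*[n]^{-1}(\bar u)$. The invariant of the cyclic algebra is therefore $\xi(\mathrm{Frob})/n$ \cite[XIV, \S1]{Se}. On the other hand $\e(\xi(\mathrm{Frob})/n)=\kappa_{\varrho_\gamma}(\bar u)^{\pm1}$ by the definition of $\cF_{\varrho_\gamma}$, again with a fixed sign.
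\end{proof}

\section{Higgs bundles and mirror symmetry in arbitrary characteristic}\label{sec5}

\subsection{Higgs bundles}
Let $C$ and $L$ be as in the introduction, and defined over $k$. After a finite extension we may assume that $C$ has a theta characteristic $\vartheta$. We take for $\Theta_J$ the line bundle of the associated symmetric theta divisor on the Jacobian $J$, and we assume that $k$ is large enough in the sense of \ref{tame}.

The moduli space $\cM$ is quasi-projective, and the Hitchin morphism
\[h:\cM\longrightarrow\cA=\bigoplus_{i=1}^nH^0(C,K^i)\]
is proper \cite{Ni}. The base has dimension $r=n^2(g-1)+1$. The Jacobian acts on $\cM$ over $\cA$, and $\det(w\cdot x)=nw+\det x$. We put $\cM_0=\det^{-1}(0)$, so that $\M=\cM_0\times_\cA\A$.

The next two propositions are well known. We include proofs in order to make clear that $p\mid n$ is allowed.

\begin{proposition}\label{smooth}
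The scheme $\cM$ is smooth of pure dimension $2r$. It carries a nowhere vanishing $2r$-form $\omega$ and a non-degenerate bilinear form on its tangent bundle, both invariant under $J$. The fibers of $h$ have dimension at most $r$.
\end{proposition}

\begin{proof}
The tangent space at $(E,\theta)$ is $\mathbb H^1$ of the complex $\End E\to\End E\otimes K$. This complex is its own Serre dual, which gives the bilinear form. By stability $\mathbb H^0$ consists of the scalars, and $\mathbb H^2$ is its dual. So the tangent space has dimension $2r$.

The stack of vector bundles is smooth of dimension $r-1$. Locally on it, represent $R\Gamma(\End E\otimes K)$ by a map of vector bundles $V^0\to V^1$, whose ranks differ by $r-1$. The trace gives a surjection $V^1\to H^1(K)$ which kills the image of $V^0$. Hence the stack of Higgs bundles has dimension at least $2r-1$ everywhere, and $\cM$ has dimension at least $2r$. It is therefore smooth.

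By Serre duality, $R\Gamma(\End E)$ and $R\Gamma(\End E\otimes K)$ have isomorphic determinants. So the canonical bundle of $\cM$ is trivial. Every global tensor field on $\cM$ is $J$-invariant, because $H^0(J,\cO_J)=k$.

Finally, let $\Gm$ act by scaling $\theta$. The bilinear form has weight one, so at a fixed point the non-positive weights span a subspace of dimension $r$. The proper scheme $h^{-1}(0)$ is covered by the corresponding Bia\l ynicki-Birula cells, and thus has dimension at most $r$. Since $\Gm$ contracts $\cA$ to $0$, the same bound holds for all fibers by semicontinuity.
\end{proof}

\subsection{Spectral curves}
A point $a\in\cA$ defines the curve $C_a$ with equation $x^n+a_1x^{n-1}+\dots+a_n=0$ in the total space of $K$. The projection $\pi:C_a\to C$ satisfies
\begin{equation}\label{push}
\pi_*\cO_{C_a}=\cO_C\oplus K^{-1}\oplus\dots\oplus K^{1-n}.
\end{equation}
In particular $C_a$ is geometrically connected.

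Let $\cA^{\sm}$ be the open set over which $C_a$ is smooth. Over it, $\cM$ is a component of the relative Picard scheme of the spectral curves \cite{BNR}. So $h$ is smooth there, and $\cM_a$ is a torsor under $P_a=\Pic^0(C_a)$. The group $J$ acts through $\pi^*:J\to P_a$. The morphism $\det$ is equivariant for the norm $\Nm:P_a\to J$, which is dual to $\pi^*$.

The canonical bundle of $C_a$ is $\pi^*K^n$. Hence $\pi^*\vartheta^n$ is a theta characteristic, and defines a symmetric theta bundle $\Theta_a$ on $P_a$.

\begin{proposition}\label{spectral}
The open set $h^{-1}(\cA^{\sm})$ is dense in $\cM$. For $a\in\cA^{\sm}(F)$, the morphism $j=\pi^*:J_F\to P_a$ is a closed immersion and $j^*\Theta_a\cong\Theta_J^{\otimes n}$.
\end{proposition}

\begin{proof}
Fix a point of the total space of $K$, lying over $y\in C$. That $C_a$ is singular at this point is expressed by three affine conditions on $a$. The vanishing of the equation and of its derivative in $x$ are independent conditions, since $K^n$ and $K^{n-1}$ are globally generated. The third is independent of these if $K^n$ has a section with a simple zero at $y$. By Riemann--Roch this holds for all but finitely many $y$. A dimension count gives $\cA^{\sm}\neq\emptyset$. By Proposition \ref{smooth} every component of $\cM$ dominates $\cA$, whence the density.

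By \eqref{push}, $H^1(\cO_C)\to H^1(\cO_{C_a})$ is injective, and a line bundle of degree zero on $C$ whose pullback has a non-zero section is trivial. So $j$ is injective on Lie algebras and on geometric points, and is a closed immersion.

Let $\mathcal P$ be a Poincar\'e bundle on $C\times J$. For a vector bundle $V$ on $C$, the line bundle $\det R\Gamma(C,\mathcal P\otimes V)^{-1}$ on $J$ depends only on the rank and the determinant of $V$. For $V=\vartheta^{\oplus n}$ it is $\Theta_J^{\otimes n}$. For
\[V=\pi_*\pi^*\vartheta^n=\bigoplus_{i=0}^{n-1}\vartheta^{n-2i}\]
it is $j^*\Theta_a$. Both vector bundles have rank $n$ and determinant $\vartheta^n$.
\end{proof}

\subsection{Fixed loci}\label{fixed}
In this subsection we work over $\kb$. A homomorphism $\gamma:\mu_n\to\Gamma$ of order $m$ factors through an embedding $\mu_m\to J$. Under the standard isomorphism $\Hom(\mu_m,J)\cong H^1(C,\ZZ/m)$, it corresponds to a connected \'etale cover $\varpi:C'\to C$ with group $G=\ZZ/m$. Explicitly, a point $\zeta$ of $\mu_m$ with values in any ring is a character of $G$, and it is sent to the line bundle $B_\zeta$ associated with $C'$ and $\zeta$.

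Let $\cM'$ be the moduli space of stable Higgs bundles of rank $n/m$ and degree $d$ on $C'$.

\begin{lemma}\label{fixedlem}
Direct image defines a finite surjective morphism $\cM'\to\cM^\gamma$ whose geometric fibers are the $G$-orbits. In particular $\cM^\gamma$ has pure codimension $2c_\gamma$ in $\cM$.
\end{lemma}

\begin{proof}
We omit the Higgs fields from the notation. For $E'\in\cM'$, the pullback $\varpi^*\varpi_*E'=\bigoplus_{\sigma\in G}\sigma^*E'$ is semistable. So $\varpi_*E'$ is semistable, hence stable, and it determines $E'$ up to the action of $G$. It is fixed by $\mu_m$ by the projection formula, since $\varpi^*B_\zeta$ is trivial.

Conversely, let $E$ be a fixed point. The pairs formed by $\zeta\in\mu_m$ and an isomorphism of Higgs bundles $E\to E\otimes B_\zeta$ constitute a central extension of $\mu_m$ by $\Gm$. Choose a splitting, by Lemma \ref{split}. It gives an action of $\mu_m$ on $\varpi^*E$, that is, a decomposition $\varpi^*E=\bigoplus_{\sigma\in G}E_\sigma$ into Higgs subbundles. A deck transformation $\sigma$ multiplies the trivialization of $\varpi^*B_\zeta$ by $\zeta(\sigma)$. Hence $G$ permutes the summands simply transitively, and $E\cong\varpi_*E_0$. The Higgs bundle $E_0$ has degree $d$, and is stable because $E$ is.

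The induced map of Hitchin bases is homogeneous for positive weights, and only $0$ maps to $0$. It is thus finite, so $\cM'\to\cM^\gamma$ is proper, and hence finite. As $C'$ has genus $m(g-1)+1$, we have $\dim\cM'=2n^2(g-1)/m+2=2r-2c_\gamma$.
\end{proof}

\begin{rmk}\label{singular}
Suppose that $p\mid n$ and that $C$ has positive $p$-rank, so that there is a $\gamma$ of order $p$. Translating by $J$ a point of $\cM^\gamma$ with $\theta=0$, we find a point $x\in\M^\gamma$. Its stabilizer contains $\mu_p$, so $[\M/\Gamma]$ is not a Deligne--Mumford stack. Also, the infinitesimal action $H^1(\cO_C)\to T_x\cM$ is not injective. Its Serre dual is the differential of $\tr$, which is therefore not surjective, and $\dim T_x\M>2r-2g$. But $\M\times J\to h^{-1}(\A)$ is finite, so $\dim\M\leq 2r-2g$ by Proposition \ref{smooth}. Thus $\M$ is singular at $x$.
\end{rmk}

\subsection{The main results}
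Here is the precise form of Theorem \ref{intro1}.

\begin{theorem}\label{main}
Let $\gamma:\mu_n\to\Gamma$, let $s$ be prime to $n$, and put $\varrho=\varrho_\gamma^s$. The complexes
\[(Rh_*\overline{\QQ}_{\ell,\cM_0})^{\varrho}\qquad\text{and}\qquad(Rh_*\overline{\QQ}_{\ell,\cM_0^\gamma})^{\varrho}[-2c_\gamma](-c_\gamma)\]
on $\cA$ are pure of weight $0$. They have the same traces of Frobenius over all finite extensions of $k$, and they are isomorphic over $\kb$.
\end{theorem}

Restricting to $\A$ and using proper base change, we get the first assertion of Theorem \ref{intro1}. The others follow by summing over $\gamma$, since $\varrho_\gamma^s$ runs once through the characters of $\Gamma(\kb)$.

For $\tau\in H$, let $\cM^\tau(\cO)$ be the set of $x\in\cM^\tau(F)$ such that $h(x)\in\cA(\cO)$. For $b\in\cA(k)$, let $\cM^\tau(\cO)_b$ be the subset on which $h(x)$ reduces to $b$. These sets are compact and open, as $h$ is proper. For $\tau=0$ and $\tau=\tau_\gamma$, the valuative criterion shows that $\cM^\tau(\cO)$ is, respectively, the set of $\cO$-points of $\cM$ and the set defined in \ref{arcs}.

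\begin{theorem}\label{integral}
For every $\tau\in H$, every $b\in\cA(k)$ and every $s$ prime to $n$,
\[\int_{\cM(\cO)_b}\chi_\tau(\det x)^s\,|\omega|=\e(sQ(\tau))\int_{\cM^\tau(\cO)_b}\chi_\tau(\det x)^s\,|\omega| .\]
\end{theorem}

Theorem \ref{intro3} is obtained by taking $s=1$ and summing over $b$.

\subsection{Proof of Theorem \ref{main}}
We assume Theorem \ref{integral}, and apply it with $\tau=\tau_\gamma$ and the exponent $\epsilon s$, where $\epsilon$ is the sign of Lemma \ref{tamelem}. By that lemma the factor in front of the second integral is $1$. On both sides the integrand is $\kappa_\varrho(\det x_0)$, where $x_0$ is the specialization of $x$.

The fibers of $\cM(\cO)\to\cM(k)$ have volume $q^{-2r}$. Those of $\cM^{\tau_\gamma}(\cO)\to\cM^\gamma(k)$ have volume $q^{-2r+c_\gamma}$, by Propositions \ref{orbvol} and \ref{smooth} and Lemma \ref{fixedlem}. Therefore
\[\sum_{x_0\in\cM(k),\ h(x_0)=b}\kappa_\varrho(\det x_0)=q^{c_\gamma}\sum_{x_0\in\cM^\gamma(k),\ h(x_0)=b}\kappa_\varrho(\det x_0).\]

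Both $\cM$ and $\cM^\gamma$ are smooth, stable under $J$ and proper over $\cA$, so Lemma \ref{isotypic} applies to them. It shows that the two complexes of the theorem are pure of weight $0$ and, after division by $\#J(k)$, that they have the same trace at $b$. The same argument applies over every finite extension of $k$. We conclude by Lemma \ref{pure}. \qed

\section{Proof of Theorem \ref{integral}}\label{sec6}

\subsection{Twists of a Hitchin fiber}
Let $a\in\cA^{\sm}(F)$. By Proposition \ref{spectral}, we may apply Proposition \ref{complement} to $(P_a,\Theta_a)$. So $\Pi_a=\ker(\Nm)$ is an abelian variety, and
\[S_a=\ker\bigl(H\to H^1(F,\Pi_a)\bigr)\]
is Lagrangian for the form $Q$, which does not depend on $a$. Moreover $\det:\cM_a\to J_F$ is smooth and surjective, and its fiber $Y_a$ over $0$ is a $\Pi_a$-torsor. By \eqref{twistclass}, the set
\[\Sigma_a=\{\tau\in H : Y_a^\tau(F)\neq\emptyset\}\]
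is empty or a coset of $S_a$.

\begin{lemma}\label{fiber}
For $\tau\in H$ and $u\in J(F)$, the fiber of $\det:\cM^\tau_a\to J_F$ over $u$ is isomorphic to $Y_a^{\tau+\delta u}$.
\end{lemma}

\begin{proof}
The fiber over $0$ is $Y_a^\tau$. The action of $J$ commutes with that of $\Gamma$, so it descends to $\cM_a^\tau$. The morphism $Y_a^\tau\times[n]^{-1}(u)\to\cM_a^\tau$ sending $(y,w)$ to $w\cdot y$ is a torsor over $\det^{-1}(u)$ for the anti-diagonal action of $\Gamma$.
\end{proof}

\subsection{Reduction by Fubini}
Fix non-zero translation invariant top degree forms $\omega_\cA$ on $\cA$ and $\omega_J$ on $J$. The form $\omega/\omega_\cA$ on $\cM_a$ corresponds to an invariant form on $P_a$. Dividing it by $\Nm^*\omega_J$, we get an invariant form on $\Pi_a$. Let $v(a)$ be the resulting volume of $\Pi_a(F)$.

Since $\Gamma$ acts on $\cM_a$ by translations, the form $\omega/\omega_\cA$ on $\cM_a^\tau$ corresponds to the same form on $P_a$ for every $\tau$. By \ref{measures} and Lemma \ref{fiber}, the fiber of
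\[(h,\det):\cM^\tau(F)\longrightarrow\cA(F)\times J(F)\]
over $(a,u)$ therefore has volume $v(a)\,\mathbf 1_{\Sigma_a}(\tau+\delta u)$.

Let $\cA_b^\flat$ be the set of points of $\cA(\cO)\cap\cA^{\sm}(F)$ which reduce to $b$. By Proposition \ref{spectral}, its inverse image has full measure in $\cM^\tau(\cO)_b$. The morphism $(h,\det)$ is smooth over $\cA^{\sm}\times J$. Finally $\delta:J(F)\to U$ is a continuous surjection of compact groups, so it sends $|\omega_J|$ to $\lambda\,du$ for a constant $\lambda>0$. For every continuous function $\varphi$ on $U$, Fubini's theorem now gives
\begin{equation}\label{fubini}
\int_{\cM^\tau(\cO)_b}\varphi(\delta\det x)\,|\omega|=\lambda\int_{\cA_b^\flat}v(a)\left(\int_U\varphi(u)\,\mathbf 1_{\Sigma_a}(\tau+u)\,du\right)|\omega_\cA| .
\end{equation}
The integrals converge absolutely, because $\cM^\tau(\cO)_b$ is compact.

\subsection{End of proof}
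Take $\varphi(u)=\e(s\langle\tau,u\rangle)$, so that $\varphi\circ\delta=\chi_\tau^s$. Apply \eqref{fubini} with this function to $\cM$ and to $\cM^\tau$. By \eqref{gauss2}, for every $a$ the inner integral for $\cM$ is $\e(sQ(\tau))$ times the inner integral for $\cM^\tau$. This proves Theorem \ref{integral}. \qed

\begin{rmk}
Formula \eqref{gauss1} gives the symmetry on a single fiber in the compact form
\[\vol(Y_a(F))=\int_{H^1(F,\Gamma)}\e(sQ(\tau))\,\vol(Y_a^\tau(F))\,d\tau .\]
An $F$-point of $[Y_a/\Gamma]$ consists of a torsor $\tau$ and a point of $Y_a^\tau(F)$. The right hand side is thus an integral over the Hitchin fiber on the $\PGL_n$ side, and $\e(sQ)$ plays the role of the function attached to the gerbe in \cite{GWZ}.
\end{rmk}

\appendix
\section{The case $n=p$}

We prove Corollary \ref{intro2}, working over $\kb$. There are $p^f-1$ non-trivial homomorphisms $\gamma:\mu_p\to\Gamma$, and each has $c_\gamma=p(p-1)(g-1)$. Fix one of them, put $\varrho=\varrho_\gamma$, and keep the notation of \ref{fixed}. By Theorem \ref{intro1}, it is enough to compute $H^*(\M^\gamma)^\varrho$.

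The group $\Gm$ contracts $\A$ and $\cA$ to the origin, and $h$ is proper. So $\M^\gamma$ and $\cM_0^\gamma$ both have the cohomology of their common fiber over $0$. Here $\cM'=\Pic^d(C')\times H^0(C',K_{C'})$. By \eqref{kunneth} and Lemma \ref{fixedlem},
\[H^*(\M^\gamma)^\varrho\otimes H^*(J)\cong H^*(\Pic^d(C'),\nu^*\cF_\varrho)^G,\]
where $\nu=\det\circ\,\varpi_*:\Pic^d(C')\to J$ is a translate of the norm.

We claim that $\nu^*\cF_\varrho$ is the constant sheaf, with $G$ acting through a non-trivial character. The sheaf $\cF_\varrho$ comes from a faithful character of the kernel $\Lambda\cong\ZZ/p$ of the isogeny $\widetilde J\to J$ dual to $J\to J/\gamma(\mu_p)$. As $\varpi^*$ kills $\gamma(\mu_p)$, the norm lifts to a surjective homomorphism $\widetilde{N}:\Pic^0(C')\to\widetilde J$. Hence $\nu$ lifts to $\tilde\nu:\Pic^d(C')\to\widetilde J$, and $\nu^*\cF_\varrho$ is constant.

Let $\sigma$ generate $G$. For $Z\in\Pic^d(C')$ we have $\tilde\nu(\sigma Z)-\tilde\nu(Z)=\beta(Z)$, where
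\[\beta:\Pic(C')\longrightarrow\Lambda,\qquad \beta(Z)=\widetilde{N}(\sigma Z-Z).\]
The homomorphism $\beta$ vanishes on the divisible group $\Pic^0(C')$. Let us check that it is surjective. By Tsen's theorem every function on $C$ is a norm from $C'$. So a divisor class of trivial norm is represented by a divisor of norm zero. Since $G$ acts freely on $C'$, such a divisor lies in the image of $\sigma-1$. Thus the kernel of the norm is $(\sigma-1)\Pic(C')$, and $\widetilde N$ maps this kernel onto $\Lambda$. As $d$ is prime to $p$, it follows that $\beta$ sends $\Pic^d(C')$ to a generator of $\Lambda$. This proves the claim.

By the Lefschetz formula, $H^1(C')\cong H^1(C)\oplus W^{\oplus(2g-2)}$, where $W$ is the sum of the non-trivial characters of $G$. So $H^*(\M^\gamma)^\varrho$ has the same Poincar\'e polynomial as a non-trivial isotypical component of the exterior algebra on $W^{\oplus(2g-2)}$. The graded trace on this algebra is $(1+z)^{(p-1)(2g-2)}$ for the identity, and
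\[\prod_{\zeta^p=1,\ \zeta\neq1}(1+\zeta z)^{2g-2}=\Bigl(\frac{1-(-z)^p}{1+z}\Bigr)^{2g-2}\]
for every other element of $G$. The Poincar\'e polynomial of a non-trivial isotypical component is the difference of these two polynomials divided by $p$. Multiplying by $(p^f-1)z^{2c_\gamma}$ gives the corollary. \qed

\end{document}
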